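\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bld}{\mathcal{I}}
\newcommand{\Cr}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\operatorname{wt}}

\title[Saturation for Levi actions on Schubert varieties]{Saturation for Levi Subgroup Actions on Schubert Varieties, and the Constituents of their Coordinate Rings}
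\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X(w)$ be a Schubert variety in any partial flag variety of $\GL_N$, and let $L$ be a Levi subgroup that stabilizes it. We show that the irreducible $L$-modules occurring in degree $r$ of the homogeneous coordinate ring of $X(w)$ are indexed by all the lattice points in the $r$th dilate of a single convex polytope. This follows from the saturation property for the $w$-refined Littlewood--Richardson coefficients, which we prove for every permutation $w$. For every element of the Weyl group we also obtain the saturation factor $2$ in types $B$, $C$ and $D$, which is optimal in types $B$ and $C$, and explicit factors in the exceptional types.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be $\GL_N$ or a simple, simply connected complex group. Fix a Borel subgroup $B$ and a maximal torus $T\subset B$, with Weyl group $W$ and root system $\Phi$. For a dominant weight $\mu$, let $V(\mu)$ be the irreducible module with highest weight vector $v_\mu$. Let $P$ be the stabilizer of $\C v_\mu$, so that $G/P\subset\mathbb P(V(\mu))$. For $w\in W$ let $X(w)=\overline{BwP/P}$, and let $\C[X(w)]$ be its homogeneous coordinate ring. Let $L\supseteq T$ be the Levi part of a standard parabolic subgroup that stabilizes $X(w)$, and write $V_L(\kappa)$ for the irreducible $L$-modules.

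When $G/P$ is a Grassmannian in its Pl\"ucker embedding, the main theorem of Hodges and Lakshmibai \cite{HL} decomposes $\C[X(w)]_r$ into duals of tensor products of skew Weyl modules. Each multiplicity is then a sum of products of Littlewood--Richardson coefficients. For general $G/P$ the multiplicities are counted by Littelmann's paths \cite{Li1}. With either rule, deciding whether a given module occurs means searching through tableaux or paths, one degree at a time. Our goal is to describe the modules that occur in all degrees at once.

The ratios $\kappa/r$ for which $V_L(\kappa)^*$ occurs in $\C[X(w)]_r$ are the rational points of a convex polytope $\Delta$, the moment polytope (cf. \cite{Br}). So two conditions are necessary for $V_L(\kappa)^*$ to occur in degree $r$: that $\kappa\in r\Delta$, and that $\kappa-r\mu\in\Z\Phi$. Whether they are sufficient is a saturation problem. It is a special case (cf. Lemma \ref{lem:levi}) of the saturation problem for the multiplicity $c_w(\lambda,\mu,\nu)$ of $V(\nu)$ in the Kostant--Kumar module
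\[
K(\lambda,w,\mu):=U(\mathfrak g)(v_\lambda\otimes v_{w\mu})\subseteq V(\lambda)\otimes V(\mu).
\]

For the longest element $w_0$ these are the tensor product multiplicities. Knutson and Tao \cite{KT} proved saturation in type $A$, and Kapovich and Millson \cite{KM} found a saturation factor in every type. The factor $2$ for classical groups is due to Belkale and Kumar \cite{BK}, Sam \cite{Sam}, and Hong and Shen \cite{HS}. A recent preprint \cite{OAI} proves saturation in type $D$. The corresponding Levi branching problem is treated in \cite{HKM}.

Less is known for other $w$. Kushwaha, Raghavan and Viswanath \cite{KRV2} proved saturation in type $A$ when $w$ avoids $312$, avoids $231$, or is a commuting product of such permutations. This covers only exponentially many of the $N!$ permutations. They also conjectured that a saturation factor exists for every $w$ in every type. For $L=T$, saturation is known in type $A$ \cite{FMS}, and in the classical types, $F_4$ and $G_2$ \cite{BJK}.

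Our proof follows the plan of Kapovich, Leeb and Millson \cite{KLM,KM} for $w=w_0$. The first step turns an invariant at some multiple of $(\lambda,\mu,\nu)$ into a triangle in a Bruhat--Tits building with side lengths $\lambda,\mu,\nu$. The second step folds one side of the triangle into the dominant chamber. The new point is that $w$ can be carried through both steps. It is the relative position of two chambers at infinity, and this position bounds the directions of the folded path in the Bruhat order (cf. Lemma \ref{lem:frames}). The third step turns the folded path into a constituent of $K(\lambda,w,\mu)$. In type $D$ this needs a lemma on folds at midpoints (cf. Proposition \ref{prop:mid}). The remaining types are reached by the averaging idea of \cite{HS}.

We may now state our results.

\begin{thmA}
Let $G=\GL_N$, and let $\mu$, $w$ and $L$ be arbitrary as above. For every $r\ge1$ and $\kappa\in\Z^N$, the module $V_L(\kappa)^*$ occurs in $\C[X(w)]_r$ if and only if $\kappa\in r\Delta$.
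\end{thmA}

\begin{thmB}
Let $G$ be simple and simply connected, and define $d$ by
\[
\begin{array}{c|ccccccc}
G&A_n&B_n,\,C_n,\,D_n&G_2&F_4&E_6&E_7&E_8\\ \hline
d&1&2&6&72&36&144&3600
\end{array}
\]
Let $w\in W$, and let $\lambda,\mu,\nu$ be dominant weights with $\lambda+\mu-\nu\in\Z\Phi$. If $c_w(M\lambda,M\mu,M\nu)>0$ for some $M\geq1$, then $c_w(d\lambda,d\mu,d\nu)>0$.
\end{thmB}

The values of $d$ are optimal in types $A$, $B$ and $C$ (cf. Example \ref{ex:sharp}). One expects $d=1$ in types $D$ and $E$ as well. We do not prove this; in type $E$ it would contain the open conjecture of Kapovich and Millson \cite{KM2} for $w=w_0$.

Section 2 collects the results that we quote. Section 3 proves Theorem B. Section 4 deduces Theorem A, together with a closed form for the decomposition when $X(w)$ is spherical.

\section{Preliminaries}

\subsection{Demazure modules and Kostant--Kumar modules}
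Until Section 4, $G$ is simple and simply connected. Let $\Lambda$ be the weight lattice, $E=\Lambda\otimes\mathbb R$, and $C\subset E$ the closed dominant chamber. Let $\alpha_i$, $\omega_i$ and $s_i$ be the simple roots, fundamental weights and simple reflections. Put $\rho=\sum\omega_i$ and $\nu^*=-w_0\nu$. The Bruhat order is written $\le$.

The Demazure module is $V_w(\mu)=U(\mathfrak b)v_{w\mu}$, and $\C[X(w)]_r\cong V_w(r\mu)^*$. Let $m_w(\mu,\kappa)$ be the multiplicity of $V_L(\kappa)$ in $V_w(\mu)$. We use three facts (cf. \cite{Ku,Ma} and \cite[Section 2]{KRV2}).
\begin{enumerate}
\item[(K1)] If $\sigma\le w$, then $K(\lambda,\sigma,\mu)\subseteq K(\lambda,w,\mu)$.
\item[(K2)] If $\lambda+\sigma\mu$ is dominant, then $V(\lambda+\sigma\mu)$ occurs in $K(\lambda,\sigma,\mu)$.
\item[(K3)] $c_w(\lambda,\mu,\nu)=\sum_{u\in W}(-1)^{\ell(u)}\dim V_w(\mu)_{u(\nu+\rho)-\rho-\lambda}$.
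\end{enumerate}

\begin{lemma}\label{lem:levi}
Let $\kappa$ be $L$-dominant. Let $\lambda=n\sum\omega_i$, the sum being over those $i$ for which $\alpha_i$ is not a root of $L$. Then $m_w(\mu,\kappa)=c_w(\lambda,\mu,\lambda+\kappa)$ for all large $n$.
\end{lemma}
\begin{proof}
If $u\notin W_L$, then $u\lambda-\lambda$ grows linearly with $n$, so the term of $u$ in (K3) vanishes for large $n$. The remaining terms give $\sum_{u\in W_L}(-1)^{\ell(u)}\dim V_w(\mu)_{u(\kappa+\rho)-\rho}$. This equals $m_w(\mu,\kappa)$ by the Weyl character formula for $L$.
\end{proof}

\subsection{Crystals and paths}
This subsection is not needed in type $A$. Let $\Cr(\mu)$ be the crystal of $V(\mu)$, with highest element $b_\mu$. For a reduced word $(i_1,\dots,i_l)$ of $w$, the Demazure crystal $\Cr_w(\mu)$ is the set of nonzero elements $f_{i_1}^{a_1}\cdots f_{i_l}^{a_l}b_\mu$.
\begin{enumerate}
\item[(C1)] (cf. \cite{Jo,KRV1}) The number $c_w(\lambda,\mu,\nu)$ counts the $b\in\Cr_w(\mu)$ with $\wt b=\nu-\lambda$ and $\varepsilon_i(b)\le\langle\lambda,\alpha_i^\vee\rangle$ for all $i$. We call such a $b$ a \emph{solution} for $(\lambda,\mu,\nu)$.
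\item[(C2)] (cf. \cite[Section 10]{Li2}, \cite{LLM}, \cite[Appendix]{KRV1}) Let $\mu=\omega_{i_1}+\dots+\omega_{i_n}$ with $i_1\le\dots\le i_n$. Let $\pi$ be a concatenation of Lakshmibai--Seshadri (LS) paths of shapes $\omega_{i_1},\dots,\omega_{i_n}$, whose successive directions lift to a weakly decreasing sequence in $W$ bounded above by $w$. Then $\pi$ represents an element of $\Cr_w(\mu)$. It is a solution if $\lambda+\pi$ stays in $C$ and ends at $\nu$.
\item[(C3)] (cf. \cite[Section 1]{Li3}, \cite[Theorem 2.3]{BZ}) Extend $(i_1,\dots,i_l)$ to a reduced word of $w_0$. The \emph{string} of $b$ is the sequence $a_1=\varepsilon_{i_1}(b)$, $a_2=\varepsilon_{i_2}(e_{i_1}^{a_1}b),\dots$. It determines $b$, and $b\in\Cr_w(\mu)$ if and only if $a_j=0$ for $j>l$. The tuples $(\lambda,\mu,\nu,a)$ in which $a$ is the string of a solution are the lattice points of a convex cone. In particular they are closed under addition.
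\end{enumerate}

We need only one kind of LS path of shape $\omega$. It has velocity $\eta\in W\omega$ on $[0,\frac12]$ and velocity $\eta'\in W\omega$ on $[\frac12,1]$. Such a path is LS if $\eta'$ is reached from $\eta$ by reflections $\zeta\mapsto s_\beta\zeta$, each of which has $\langle\zeta,\beta^\vee\rangle$ even and lowers the length $\ell(\zeta)=\#\{\delta>0\mid\langle\zeta,\delta^\vee\rangle<0\}$ by exactly one.

\subsection{The building}\label{sec:building}
Here $G$ is simply laced, and the invariant form on $E$ is scaled so that $(\alpha,\alpha)=2$ for roots. Thus $\Lambda$ is also the coweight lattice. Our references are \cite{AB,BH,Ti}.

Let $F=\C((t))$, and let $\Bld$ be the Bruhat--Tits building of $G(F)$. It is a simplicial complex and a complete CAT(0) space, on which $G(F)$ acts preserving the types of vertices. The standard apartment is $E$, with walls $(x,\beta)\in\Z$. The group $G(\C[[t]])$ fixes $0$, and for $\gamma\in\Z\Phi$ the element $t^\gamma$ translates $E$ by $-\gamma$. The special vertices of $E$ are the points of $\Lambda$. Any two points $p,q$ lie in an apartment, and $D(p,q)\in C$ denotes the dominant representative of $q-p$ there.

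The chambers at infinity are the cosets $\xi=gB(F)$. A \emph{chart for $\xi$} is a map $E\to\Bld$, $x\mapsto gx$, with $g\in\xi$. Every alcove lies in a chart for $\xi$, and two such charts differ on their overlap by a translation in $\Z\Phi$. For $\epsilon\in C$ and $p=gx$, the point
\[
p+_\xi\epsilon:=g(x+\epsilon)
\]
does not depend on the chart. The map $p\mapsto p+_\xi\epsilon$ is $1$-Lipschitz, because the distance between asymptotic rays is convex and bounded. If $\epsilon\in\Lambda$, this map takes each alcove isometrically onto an alcove, and it permutes the types of vertices through the class of $\epsilon$ in $\Lambda/\Z\Phi$. If $\xi,\xi'$ are $s_i$-adjacent and $s_i\epsilon=\epsilon$, then $p+_\xi\epsilon=p+_{\xi'}\epsilon$, since the two rays have the same endpoint at infinity.

Fix $g\in\xi$, and let $U$ be the unipotent radical of $B$. The formula $b(gux)=-(\epsilon,x)$, for $u\in U(F)$ and $x\in E$, defines $|\epsilon|$ times a Busemann function. Thus $b$ is Lipschitz, and
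\begin{equation}\label{eq:bus}
\dist(z,p+_\xi R\epsilon)^2=R^2|\epsilon|^2+2R\,(b(z)-b(p))+o(R)\qquad(R\to\infty).
\end{equation}

Finally let $k=1,2,6,12,60$ in types $A,D,E_6,E_7,E_8$. Every nonzero $(\omega_i,\beta)$ with $\beta\in\Phi$ divides $k$, and every vertex of $E$ lies in $\frac1k\Lambda$. The building $\Bld$ embeds $G(F)$-equivariantly in the building over $\C((t^{1/k}))$, by a map that is multiplication by $k$ on $E$. This map takes all vertices to special vertices.

\section{Saturation results}

In Sections \ref{sec:triangle}--\ref{sec:mid} the group $G$ is simply laced.

\subsection{Chains}

\begin{definition}
A \emph{$w$-chain} for $(\lambda,\mu,\nu)$ consists of dominant weights $\mu_1,\dots,\mu_n$ with sum $\mu$, and elements $w\ge\sigma_1\ge\dots\ge\sigma_n$. We require that every $\lambda_j:=\lambda+\sigma_1\mu_1+\dots+\sigma_j\mu_j$ is dominant, and that $\lambda_n=\nu$.
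\end{definition}

The following lemma is a simple case of the path model. Compare the flag composition lemma of \cite{OAI}.

\begin{lemma}\label{lem:chain}
If $(\lambda,\mu,\nu)$ has a $w$-chain, then $c_w(\lambda,\mu,\nu)>0$.
\end{lemma}
\begin{proof}
We induct on $n$, the case $n=0$ being trivial. By (K2) and complete reducibility there is a $G$-map $\varphi:V(\lambda)\otimes V(\mu_1)\to V(\lambda_1)$ with $\varphi(v_\lambda\otimes v_{\sigma_1\mu_1})=v_{\lambda_1}$. Put $\mu'=\mu-\mu_1$, and embed $V(\mu)$ in $V(\mu_1)\otimes V(\mu')$. Then $\varphi\otimes1$ sends $v_\lambda\otimes v_{\sigma_1\mu}$ to $v_{\lambda_1}\otimes v_{\sigma_1\mu'}$, up to a nonzero scalar. So $K(\lambda,\sigma_1,\mu)$ surjects onto $K(\lambda_1,\sigma_1,\mu')$, which contains $V(\nu)$ by induction. Now apply (K1).
\end{proof}

\subsection{From an invariant to a triangle}\label{sec:triangle}
The idea of finding a triangle as a fixed point of three translations is from \cite{KLM}. We give a direct proof that keeps track of the chambers.

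\begin{proposition}\label{prop:triangle}
Let $\lambda+\mu-\nu\in\Z\Phi$ and $c_w(M\lambda,M\mu,M\nu)>0$. Put $\xi_1=B(F)$ and $\xi_2=wB(F)$. Then there is a special vertex $o\in\Bld$ such that
\[
x:=o+_{\xi_1}k\lambda\quad\text{and}\quad y:=x+_{\xi_2}k\mu\qquad\text{satisfy}\qquad D(o,y)=k\nu.
\]
\end{proposition}
\begin{proof}
Write $(\epsilon_1,\epsilon_2,\epsilon_3)=(\lambda,\mu,\nu^*)$, and let $v_i$ be the highest weight vector of $V(M\epsilon_i)$. Let $g_1=1$, and let $g_2\in G$ represent $w$. Some $G$-map $V(M\lambda)\otimes V(M\mu)\to V(M\nu)$ is nonzero on $g_1v_1\otimes g_2v_2$, and the orbit of $v_3$ spans $V(M\nu)^*$. So there are $g_3\in G$ and an invariant trilinear form $\tau$ with $\tau(g_1v_1,g_2v_2,g_3v_3)=1$. Put $\xi_3=g_3B(F)$. Let $b_i$ be the function attached to $(g_i,\epsilon_i)$ in Section \ref{sec:building}, and let $f=b_1+b_2+b_3$.

\smallskip\noindent\textbf{Step 1: $f$ is bounded below.}
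Let $h\in G(F)$. For each $i$, write $h=g_iu\,t^\gamma h'$ with $u\in U(F)$, $\gamma\in\Z\Phi$ and $h'\in G(\C[[t]])$. Then $b_i(h0)=(\epsilon_i,\gamma)$, and
\[
h^{-1}g_iv_i\in t^{-Mb_i(h0)}\,V(M\epsilon_i)\otimes\C[[t]].
\]
By the invariance of $\tau$ we get $1\in t^{-Mf(h0)}\C[[t]]$, that is, $f(h0)\ge0$. Every point is within a bounded distance of $G(F)0$, and $f$ is Lipschitz. This proves the claim.

\smallskip\noindent\textbf{Step 2: almost fixed points.}
Define the $1$-Lipschitz map
\[
\Psi(p)=((p+_{\xi_1}\epsilon_1)+_{\xi_2}\epsilon_2)+_{\xi_3}\epsilon_3,
\]
and fix $z\in\Bld$. The point $p'=p+_{\xi_i}\epsilon_i$ lies at the fraction $1/R$ of the geodesic from $p$ to $p+_{\xi_i}R\epsilon_i$. The CAT(0) inequality gives
\[
\dist(z,p')^2\le(1-\tfrac1R)\dist(z,p)^2+\tfrac1R\dist(z,p+_{\xi_i}R\epsilon_i)^2-(R-1)|\epsilon_i|^2 .
\]
Letting $R\to\infty$ and using \eqref{eq:bus}, we obtain
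\[
\dist(z,p')^2\le\dist(z,p)^2+2(b_i(z)-b_i(p))+|\epsilon_i|^2 .
\]
Apply this to the three moves of $\Psi$. They have bounded length and the $b_i$ are Lipschitz. Hence, by Step 1, there are constants $c_0,c$ such that for all $p$
\[
\dist(z,\Psi p)^2\le\dist(z,p)^2+2(f(z)-f(p))+c_0\le\dist(z,p)^2+c .
\]
For $0<s<1$, send $p$ to the point at the fraction $1-s$ of the geodesic from $z$ to $\Psi p$. This map is a contraction, so it has a fixed point $p_s$. Put $R=\dist(z,\Psi p_s)$. Then $R^2\le(1-s)^2R^2+c$, so $sR^2\le c$. Therefore $\dist(p_s,\Psi p_s)=sR\le\sqrt{cs}$.

\smallskip\noindent\textbf{Step 3: a fixed vertex.}
Since $\lambda+\mu+\nu^*\in\Z\Phi$, the map $\Psi$ is simplicial and preserves types. Choose a vertex $o$ at which $p_s$ has barycentric coordinate at least $1/(1+\dim E)$. Barycentric coordinates, extended by zero, are uniformly Lipschitz on $\Bld$. So for small $s$, the point $o$ is a vertex of the smallest simplex containing $\Psi p_s$. The point $\Psi o$ is a vertex of that simplex too, and it has the same type. Hence $\Psi o=o$.

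Now pass to the building over $\C((t^{1/k}))$, which we identify with $\Bld$. The chambers $\xi_i$ are defined over $\C$. The vertex $o$ becomes special, and each $\epsilon_i$ is multiplied by $k$. Then $y+_{\xi_3}k\nu^*=o$, so $D(o,y)=k\nu$.
\end{proof}

\subsection{Frames and the Bruhat order}
Fix a special vertex $o$. Each alcove $\mathfrak a$ lies in an apartment with $o$, and there it lies in a single Weyl chamber based at $o$. So in a chart for $\xi$, the restriction of $D(o,\cdot)$ to $\mathfrak a$ is given by an element of $W\ltimes\Lambda$. Let $\sigma_\xi(\mathfrak a)\in W$ be its linear part.

\begin{definition}
For $p\in\Bld$, let $\mathfrak a_\xi(p)$ be the closed alcove that contains $p+_\xi\epsilon$ for all small $\epsilon\in C$. The \emph{frame} at $p$ is $\sigma_\xi(p):=\sigma_\xi(\mathfrak a_\xi(p))$. It is characterized by
\[
D(o,p+_\xi\epsilon)=D(o,p)+\sigma_\xi(p)\epsilon\qquad\text{for small }\epsilon\in C.
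\]
\end{definition}

\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item[(a)] Let $p'=p+_\xi\epsilon$ with $\epsilon\in C$. Then $\sigma_\xi(p')$ is obtained from $\sigma_\xi(p)$ by a sequence of steps $\sigma\mapsto\sigma s_\beta<\sigma$. In a chart for $\xi$, each such $\beta>0$ satisfies $(p,\beta)<n\le(p',\beta)$ for some integer $n$. In particular $\sigma_\xi(p')\le\sigma_\xi(p)$.
\item[(b)] Let $x=o+_{\xi_1}\lambda$, with $\xi_1=B(F)$ and $\xi_2=wB(F)$. Then $\sigma_{\xi_2}(x)\le w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Work in a chart for $\xi$ that contains $p$. A minimal gallery from $\mathfrak a_\xi(p)$ to $\mathfrak a_\xi(p')$ crosses only walls $(\cdot,\beta)=n$ with $\beta>0$ and $(p,\beta)<n\le(p',\beta)$. It crosses each from the lower side to the upper side. Consider one crossing, from $\mathfrak a$ to $\mathfrak a'$, and let $\sigma=\sigma_\xi(\mathfrak a)$. The two affine maps agree on the wall, so $\sigma_\xi(\mathfrak a')$ is $\sigma$ or $\sigma s_\beta$.

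Suppose that it is $\sigma s_\beta$. Let $q$ be an interior point of the common face, and let $\zeta=D(o,q)$. The function $R\mapsto\dist(o,q+R\beta)^2$ is convex. Its left and right derivatives at $0$ are $2(\zeta,\sigma\beta)$ and $-2(\zeta,\sigma\beta)$, so $(\zeta,\sigma\beta)\le0$. For small $R>0$, the dominant vector $D(o,q-R\beta)=\zeta-R\sigma\beta$ therefore pairs negatively with $\sigma\beta$. Hence $\sigma\beta<0$, that is, $\sigma s_\beta<\sigma$.

(b) We have $D(o,x+_{\xi_1}\epsilon)=\lambda+\epsilon$, so $\sigma_{\xi_1}(x)=1$. Suppose $\xi$ and $\xi'$ are $s_i$-adjacent. Then $x+_\xi\epsilon=x+_{\xi'}\epsilon$ for all $\epsilon\in C$ fixed by $s_i$, and these $\epsilon$ span the hyperplane of $s_i$. So $\sigma_{\xi'}(x)$ is $\sigma_\xi(x)$ or $\sigma_\xi(x)s_i$. Join $\xi_1$ to $\xi_2$ by a gallery whose type is a reduced word for $w$. Then $\sigma_{\xi_2}(x)$ is the product of a subword, so it is at most $w$.
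\end{proof}

\begin{proposition}\label{prop:ksquare}
Let $\lambda+\mu-\nu\in\Z\Phi$ and $c_w(M\lambda,M\mu,M\nu)>0$. Then $(k^2\lambda,k^2\mu,k^2\nu)$ has a $w$-chain. Consequently $c_w(k^2\lambda,k^2\mu,k^2\nu)>0$.
\end{proposition}
\begin{proof}
Take $o,x,y$ from Proposition \ref{prop:triangle}, and write $k\mu=\omega_{i_1}+\dots+\omega_{i_n}$. In a chart for $\xi_2$, travel from $x$ to $y$ through the special vertices
\begin{equation}\label{eq:path}
p_0=x,\qquad p_j=p_{j-1}+_{\xi_2}\omega_{i_j}.
\end{equation}
Cut each segment into $k$ equal pieces. Every nonzero $(\omega_{i_j},\beta)$ divides $k$, so no wall crosses the interior of a piece. A piece that starts at $p$ therefore lies in $\mathfrak a_{\xi_2}(p)$. Along it, the dominant vector $D(o,\cdot)$ changes by $\frac1k\sigma_{\xi_2}(p)\omega_{i_j}$.

By Lemma \ref{lem:frames}, the frames of the successive pieces decrease weakly, and the first is at most $w$. Also $D(o,x)=k\lambda$ and $D(o,y)=k\nu$. Multiplying by $k$ gives the required chain, and Lemma \ref{lem:chain} gives the last assertion.
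\end{proof}

This proves Theorem B in types $A$ and $E$.

\subsection{Folds at midpoints}\label{sec:mid}
We now remove the second factor $k$ in type $D$. Fix a fundamental weight $\omega$ with $|(\omega,\beta)|\le2$ for all roots $\beta$. In type $D$ every fundamental weight has this property.

The idea of reflecting part of a path to bring it closer to an LS path is from Gaussent and Littelmann \cite{GL}. What we must add is control of dominance and of the Bruhat order. For $w=w_0$ in type $D$, folds at midpoints are handled in \cite{OAI} by explicit invariant covectors instead.

Write $u\succeq v$ if $v$ is reached from $u$ by steps $x\mapsto s_\beta x<x$ with $(x\omega,\beta)$ even. In this case $u\omega\equiv v\omega$ modulo $2\Z\Phi$. For $\eta\in W\omega$ put
\[
\chi(\eta)=\#\{\delta>0\mid(\eta,\delta)=-1\}.
\]

\begin{lemma}\label{lem:LS}
If $u\succeq v$ and $\chi(u\omega)\le\chi(v\omega)$, then the path with velocities $u\omega,v\omega$ and a break at time $\frac12$ is LS.
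\end{lemma}
\begin{proof}
We can pass from $u\omega$ to $v\omega$ by links $\zeta\mapsto\zeta+2\beta$ with $\beta>0$ and $(\zeta,\beta)=-2$. Take a longest such sequence, and consider one link. Call $\delta>0$ a summand if $\beta-\delta$ is a positive root. The reflection $s_\beta$ permutes the positive roots other than $\beta$ and the summands.

The values of $\zeta$ on a pair of summands $\delta,\beta-\delta$ are $\{-1,-1\}$ or $\{-2,0\}$. If $(\zeta,\delta)=-2$, then the link can be refined through $\zeta+2\delta$, contrary to maximality. So every summand pairs to $-1$ with $\zeta$ and to $1$ with $\zeta+2\beta$. If there are $m$ summands, the link lowers $\chi$ by $m$ and $\ell$ by $m+1$. The hypothesis forces $m=0$ for every link.
\end{proof}

Let $s=s_\alpha$ be a simple reflection. Put $x^-=\min(x,sx)$ and $x^+=\max(x,sx)$. Both operations preserve the Bruhat order. If $u\succeq v$, then:
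\begin{enumerate}
\item[(i)] if $(u\omega,\alpha)$ is odd, then $su\succeq sv$;
\item[(ii)] if $(u\omega,\alpha)$ is even, then $u^+\succeq u^-$, $u^-\succeq v^-$ and $u^+\succeq v^+$.
\end{enumerate}
It suffices to check these for a single step. A step with root $\beta\ne\alpha$ is carried by $s$ to a step with root $s\beta$, which gives both claims. A step with root $\alpha$ occurs only in case (ii), and it changes neither $u^-$ nor $u^+$.

\begin{lemma}\label{lem:raise}
Let $u\succeq v$, $\eta=u\omega$ and $\eta'=v\omega$. If $\chi(\eta)>\chi(\eta')$, then there are a root $\delta>0$ and a pair $\tilde u\succeq\tilde v$ with
\[
\tilde u\le u,\qquad\tilde v\ge v,\qquad\tilde u\omega=\eta+\delta,\qquad\tilde v\omega=\eta'-\delta .
\]
\end{lemma}
\begin{proof}
We induct on $\ell(u)$. The hypothesis forces $u\ne1$, so choose $s=s_\alpha$ with $su<u$. Put $a=(\eta,\alpha)\le0$ and $a'=(\eta',\alpha)$. These have the same parity. If $(a,a')=(-1,1)$, take $\delta=\alpha$ and the pair $(su,sv)$.

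Otherwise $a=a'=-1$, or both are even. By (i) or (ii) we have $su\succeq v^-$, and $\chi(su\omega)-\chi(v^-\omega)=\chi(\eta)-\chi(\eta')$. Induction gives $\delta_1>0$ and $x\succeq y$ with
\[
x\le su,\qquad y\ge v^-,\qquad x\omega=s\eta+\delta_1,\qquad y\omega=v^-\omega-\delta_1 .
\]
It follows that $x^+\le u$ and $y^+\ge v$. Since $|x\omega|=|s\eta|$, we have $(s\eta,\delta_1)=-1$, and so $\delta_1\ne\alpha$. Thus $s\delta_1>0$ and $e:=(\delta_1,\alpha)\in\{0,\pm1\}$.

\smallskip\noindent\textbf{Case 1:} $a'=2$. Here $v^-=v$. If $a=0$, take $\delta=\delta_1$ and the pair $(x,y)$. If $a=-2$, then $(x\omega,\alpha)=2+e$ and $(y\omega,\alpha)=2-e$, so $e=0$. Take $\delta=\delta_1$ and the pair $(sx,y)$; note that $sx=x^+\succeq x$.

\smallskip\noindent\textbf{Case 2:} $a'\le0$. Here $v^-\omega=s\eta'$. The numbers $(x\omega,\alpha)=e-a$ and $(y\omega,\alpha)=-a'-e$ are at least $-1$ and have the same parity.
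\begin{itemize}
\item If they are even, then $x^+\omega=sx\omega$ and $y^+\omega=sy\omega$. Take $\delta=s\delta_1$ and the pair $(x^+,y^+)$, using (ii).
\item If $(y\omega,\alpha)=1$, then $sy=y^+$ and $sx\le x^+$. Take $\delta=s\delta_1$ and the pair $(sx,sy)$, using (i).
\item If $(y\omega,\alpha)=-1$, then $a'=0$ and $e=1$. As $a$ is even and $e-a\le2$, we get $a=0$. Also $y=y^+$. Take $\delta=\delta_1$ and the pair $(x,y)$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{prop:mid}
Let $u\succeq v$. Suppose that $\lambda$, $\lambda+\frac12u\omega$ and $\lambda':=\lambda+\frac12(u\omega+v\omega)$ are dominant, with $\lambda\in\Lambda$. Then there are $u\ge x\ge y\ge v$ such that the path with velocities $x\omega,y\omega$ and a break at time $\frac12$ is LS and, started at $\lambda$, stays in $C$ and ends at $\lambda'$.
\end{proposition}
\begin{proof}
Consider the pairs $x\succeq y$ with $x\le u$, $y\ge v$ and $x\omega+y\omega=u\omega+v\omega$, whose midpoint $m=\lambda+\frac12x\omega=\lambda'-\frac12y\omega$ satisfies
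\begin{equation}\label{eq:weak}
(m,\beta)\ge-\tfrac12\qquad\text{for all roots }\beta>0 .
\end{equation}
The pair $(u,v)$ is one of them. Choose one for which $(m,\rho)$ is maximal.

Suppose that $m$ is not dominant. Then $(m,\alpha)=-\frac12$ for some simple root $\alpha$. Since $\lambda$ and $\lambda'$ are dominant weights, this forces $(x\omega,\alpha)=-1$ and $(y\omega,\alpha)=1$. By (i), the pair $(s_\alpha x,s_\alpha y)$ meets our conditions, as its midpoint $s_\alpha m=m+\frac12\alpha$ again satisfies \eqref{eq:weak}. This contradicts maximality, so $m$ is dominant.

Suppose that $\chi(x\omega)>\chi(y\omega)$. Then Lemma \ref{lem:raise} gives a pair with midpoint $m+\frac12\delta$. This satisfies \eqref{eq:weak}, because $m$ is dominant and $(\delta,\beta)\ge-1$ for positive roots $\delta,\beta$. Again maximality is contradicted. So Lemma \ref{lem:LS} applies.
\end{proof}

\begin{corollary}\label{cor:D}
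Let $\lambda+\mu-\nu\in\Z\Phi$ and $c_w(M\lambda,M\mu,M\nu)>0$. Suppose that $\mu$ is a sum of fundamental weights that pair to at most $2$ with every root. Then $c_w(k\lambda,k\mu,k\nu)>0$.
\end{corollary}
\begin{proof}
Use the path \eqref{eq:path} with $i_1\le\dots\le i_n$. Let $u_j$ be the frame at $p_{j-1}$, and $v_j$ the frame at the midpoint of the $j$th segment. Walls can cross the interior of this segment only at the midpoint. So along it, $D(o,\cdot)$ moves with velocity $u_j\omega_{i_j}$ and then with velocity $v_j\omega_{i_j}$.

By Lemma \ref{lem:frames} we have $w\ge u_1$ and $v_j\ge u_{j+1}$. By the same lemma, $v_j$ is reached from $u_j$ by steps $\sigma\mapsto\sigma s_\beta=s_{\sigma\beta}\sigma<\sigma$ with $(\omega_{i_j},\beta)=2$. Hence $u_j\succeq v_j$, relative to $\omega_{i_j}$. Apply Proposition \ref{prop:mid} to each segment. By (C2), the concatenation of the resulting paths is a solution for $(k\lambda,k\mu,k\nu)$, and (C1) finishes the proof.
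\end{proof}

This proves Theorem B in type $D$. It also lowers $d$ to $6$, $12$ and $60$ in types $E_6$, $E_7$ and $E_8$ for such $\mu$, which include the minuscule and adjoint weights.

\subsection{Diagram automorphisms and the proof of Theorem B}
It remains to treat the pairs of types
\[
(G,\hat G)=(B_n,A_{2n-1}),\quad(C_n,A_{2n-1}),\quad(F_4,E_6),\quad(G_2,D_4).
\]
Let $\theta$ be the diagram automorphism of $\hat G$, of order $q=2,2,2,3$ respectively. Its orbits $O_j$ are indexed by the simple roots of $G$, and no orbit contains two adjacent nodes. Put $m_j=1$, except that $m_n=2$ in type $C_n$, where $O_n$ is the middle node.

The linear map $\mu\mapsto\hat\mu$ given by $\omega_j\mapsto m_j\sum_{i\in O_j}\omega_i$ sends $\alpha_j$ to $m_j\sum_{i\in O_j}\alpha_i$. The substitution $s_j\mapsto\prod_{i\in O_j}s_i$ defines an embedding $w\mapsto\hat w$, which takes reduced words to reduced words and $w_0$ to the longest element. By \cite[Theorem 5.1]{Ka} there is an injection $S:\Cr(\mu)\to\Cr(\hat\mu)$ with $S(b_\mu)=b_{\hat\mu}$ and
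\[
S(f_jb)=\prod_{i\in O_j}f_i^{m_j}S(b),\qquad\varepsilon_i(Sb)=m_j\varepsilon_j(b)\ \ (i\in O_j),\qquad\wt Sb=\widehat{\wt b},
\]
where $S(0)=0$.

\begin{proposition}
If Theorem B holds for $\hat G$ with the factor $d$, then it holds for $G$ with the factor $qd$.
\end{proposition}
\begin{proof}
The averaging below is that of Hong and Shen \cite{HS}, carried out in string coordinates. By (C1) there is a solution for $w$ and $M(\lambda,\mu,\nu)$. Its image under $S$ is a solution for $\hat w$ and $M(\hat\lambda,\hat\mu,\hat\nu)$. Since $\hat\lambda+\hat\mu-\hat\nu$ lies in the root lattice, there is a solution $\hat b$ for $\hat w$ and $d(\hat\lambda,\hat\mu,\hat\nu)$.

Take a reduced word $(j_1,j_2,\dots)$ for $w_0$ that begins with a reduced word $(j_1,\dots,j_l)$ for $w$. Substituting gives a word for $\hat G$ made of the blocks $O_{j_1},O_{j_2},\dots$. The elements $\hat b,\theta\hat b,\dots,\theta^{q-1}\hat b$ are all solutions. The nodes in a block are not adjacent, so their strings are obtained from one another by permuting the coordinates within each block.

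By (C3), the sum of these $q$ strings is the string of a solution $\hat b'$ for $qd(\hat\lambda,\hat\mu,\hat\nu)$. This string is constant on each block, and it is divisible by $q$ on blocks of size one. So its value on the $h$th block is $m_{j_h}a_h$ for an integer $a_h$, with $a_h=0$ for $h>l$. Then $b=f_{j_1}^{a_1}\cdots f_{j_l}^{a_l}b_{qd\mu}$ satisfies $S(b)=\hat b'$. Hence $b$ is a solution for $w$ and $qd(\lambda,\mu,\nu)$.
\end{proof}

Together with Proposition \ref{prop:ksquare} and Corollary \ref{cor:D}, this completes the proof of Theorem B.

\section{Consequences for the decomposition}
\setcounter{equation}{0}
\renewcommand{\theequation}{\thesection.\arabic{equation}}

The highest weight vectors for $L$ in $\C[X(w)]$ span a finitely generated domain. So the pairs $(r,\kappa)$ with $m_w(r\mu,\kappa)>0$ form a finitely generated semigroup. The polytope $\Delta$ is the slice at $r=1$ of the cone that they span. For a weight $\kappa$, the condition $\kappa\in r\Delta$ thus means that $m_w(Mr\mu,M\kappa)>0$ for some $M\geq 1$.

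\begin{theorem}\label{thm:levi}
Let $G$ and $d$ be as in Theorem B. If $\kappa\in r\Delta$ and $\kappa-r\mu\in\Z\Phi$, then $V_L(d\kappa)^*$ occurs in $\C[X(w)]_{dr}$.
\end{theorem}
\begin{proof}
Choose $M$ with $m_w(Mr\mu,M\kappa)>0$. Take $\lambda$ as in Lemma \ref{lem:levi}, with $n$ so large that $\lambda+\kappa$ is dominant and the lemma applies to both $M(\lambda,r\mu,\kappa)$ and $d(\lambda,r\mu,\kappa)$. Now apply Theorem B to $(\lambda,r\mu,\lambda+\kappa)$.
\end{proof}

The next result contains Theorem A. Its third condition describes the polytope without reference to representations.

\begin{theorem}
Let $G=\GL_N$, $r\ge1$ and $\kappa\in\Z^N$. The following are equivalent.
\begin{enumerate}
\item[(i)] $V_L(\kappa)^*$ occurs in $\C[X(w)]_r$.
\item[(ii)] $\kappa\in r\Delta$.
\item[(iii)] There are dominant vectors $\mu_1,\dots,\mu_n\in\mathbb Q^N$ with sum $r\mu$, and permutations $w\ge\sigma_1\ge\dots\ge\sigma_n$, such that $\kappa=\sigma_1\mu_1+\dots+\sigma_n\mu_n$ and every partial sum is $L$-dominant.
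\end{enumerate}
\end{theorem}
\begin{proof}
Each condition implies that $\kappa$ and $r\mu$ have the same coordinate sum, so that $\kappa-r\mu\in\Z\Phi$. We may therefore work with $\mathrm{SL}_N$.

(ii) $\Rightarrow$ (i) is Theorem \ref{thm:levi} with $d=1$.

(i) $\Rightarrow$ (iii). By Lemma \ref{lem:levi} and Proposition \ref{prop:ksquare} with $k=1$, the triple $(\lambda,r\mu,\lambda+\kappa)$ has a $w$-chain. Its partial sums are $L$-dominant because $\lambda$ is orthogonal to the roots of $L$.

(iii) $\Rightarrow$ (ii). Let $M$ clear the denominators. For $\lambda$ as in Lemma \ref{lem:levi} and sufficiently large, the data give a $w$-chain for $(\lambda,Mr\mu,\lambda+M\kappa)$. Lemmas \ref{lem:chain} and \ref{lem:levi} give $m_w(Mr\mu,M\kappa)>0$.
\end{proof}

The $L$-spherical Schubert varieties have been classified in Grassmannians \cite{HL2}, in $G/B$ \cite{GHY,CS}, and in $\GL_N/P$ \cite{Min}. For those of type $A$ the polytope determines the whole decomposition.

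\begin{corollary}
If $X(w)\subseteq\GL_N/P$ is a spherical $L$-variety, then
\[
\C[X(w)]_r\cong\bigoplus_{\kappa\in r\Delta\cap\Z^N}V_L(\kappa)^*\qquad\text{for all }r\ge1 .
\]
\end{corollary}
\begin{proof}
The ratio of two highest weight vectors of the same degree and weight is a rational function invariant under $B\cap L$. It is constant because this group has a dense orbit. So all multiplicities are at most one, and Theorem A applies.
\end{proof}

\begin{example}\label{ex:sharp}
Let $G$ be of type $B_n$ or $C_n$ with $n\ge2$. Let $w$ be the longest element for the subdiagram of type $B_2$. Let $\mu$ be the fundamental weight at the long root of this subdiagram, and let $L$ be the Levi subgroup of its short root. Then $X(w)$ is a quadric threefold, and $V_w(\mu)$ is the vector representation of $\mathrm{SO}_5$. Under $L$ it splits into modules of dimensions $1$, $3$ and $1$.

Let $\kappa$ be the middle weight, so that $\mu-\kappa\in\Z\Phi$. The one-dimensional module $V_L(\kappa)^*$ does not occur in degree $1$. However, $V_L(2\kappa)^*$ occurs in degree $2$, as the product of the two one-dimensional summands. So $d=1$ fails in Theorem \ref{thm:levi}, and hence in Theorem B.
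\end{example}

\begin{remark}
We do not expect the values of $d$ to be optimal in type $D$ or in the exceptional types. For $w=w_0$, smaller factors are known in type $D$ \cite{OAI} and in type $G_2$ \cite{KM2}. In type $D$ our only loss is the base change in Proposition \ref{prop:triangle}. If the triangle could always be chosen with special vertices before that base change, then the proof of Corollary \ref{cor:D} would give $d=1$ for every $w$.
\end{remark}

\end{document}
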